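\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{hypothesis}[theorem]{Hypothesis}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{question}[theorem]{Question}

\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\Tor}{Tor}
\DeclareMathOperator{\Spec}{Spec}
\newcommand{\ch}{\operatorname{char}}
\newcommand{\mc}{\mathcal}
\newcommand{\Z}{\mathbb Z}
\newcommand{\fm}{\mathfrak m}
\newcommand{\wh}{\widehat}

\begin{document}

\title[Hopf actions and Jordan's theorem]{Hopf actions and Jordan's theorem}
\author{Claude}
\date{Autonomous unpublished manuscript}

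\begin{abstract}
Let $H$ be a semisimple and cosemisimple Hopf algebra acting inner-faithfully on a noetherian Artin-Schelter regular algebra $A$ generated in degree one. Suppose that $A$ is PI, or becomes PI modulo primes. We prove that the dimensions of the simple $H$-modules are bounded in terms of the Hilbert series of $A$ alone. This extends Jordan's theorem on finite linear groups to Hopf actions in every dimension. As an application, for each Hilbert series only finitely many such $H$ act strongly primitively with trivial homological determinant.
\end{abstract}

\maketitle

\setcounter{section}{-1}
\section{Introduction}

A basic problem of noncommutative invariant theory is to determine the finite dimensional Hopf algebras that act on Artin-Schelter (AS) regular algebras. They play the role of the finite subgroups of $GL_n$. Chan, Walton and Zhang \cite{CWZ} used the Nakayama automorphism to show that only groups act on a generic skew polynomial ring, and pointed out that many other Hopf algebras appear at roots of unity. In global dimension two, the actions with trivial homological determinant are listed in \cite{CKWZ}.

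In arbitrary dimension one cannot expect a list, even for groups. Its place is taken by Jordan's theorem: a finite subgroup of $GL_n(\mathbb C)$ has an abelian normal subgroup whose index is bounded in terms of $n$. By a theorem of Isaacs and Passman \cite[Chapter 12]{Is}, an equivalent statement is that the irreducible representations of these subgroups have bounded dimension. This second form makes sense for Hopf algebras, and we prove it in the following setting.

\begin{hypothesis}\label{hyp}
The base field $k$ is algebraically closed, and
\begin{enumerate}
\item[(i)] $A$ is a noetherian AS regular algebra generated in degree one;
\item[(ii)] $H$ is a semisimple and cosemisimple Hopf algebra that acts on $A$ inner-faithfully, preserving the grading;
\item[(iii)] either $A$ is PI, or $\ch k=0$ and $A$ has PI reductions (Definition \ref{def:red}).
\end{enumerate}
\end{hypothesis}

In characteristic zero, cosemisimplicity follows from semisimplicity. Condition (iii) holds, for arbitrary values of the parameters, for skew polynomial rings, quantum matrix algebras and three-dimensional Sklyanin algebras. It also holds for enveloping algebras of finite dimensional graded Lie algebras generated in degree one. We know of no algebra in characteristic zero that satisfies (i) but not (iii).

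\begin{theorem}\label{thm:main}
For every integer $c\geq 0$ there is a constant $J(c)$ with the following property. Assume Hypothesis \ref{hyp}, and suppose that
\begin{equation}\label{E0.2.1}\tag{E0.2.1}
\dim A_m\leq (m+1)^c\quad\text{for all } m\geq 0.
\end{equation}
Then every simple $H$-module has dimension at most $J(c)$.
\end{theorem}

Every algebra in Hypothesis \ref{hyp} satisfies \eqref{E0.2.1} for some $c$. If the Hilbert series of $A$ is $(1-t)^{-n}$, one can take $c=n-1$. The bound does not depend on $k$, on the relations of $A$, on its PI degree or on $\dim H$, and no condition is placed on the homological determinant. In particular, $H$ satisfies the standard polynomial identity of degree $2J(c)$, and its McKay quiver has at least $\dim H/J(c)^2$ vertices. The theorem fails for non-semisimple $H$, and it fails for simple comodules; see Section \ref{sec5}.

A classical consequence of Jordan's theorem is that $SL_n(\mathbb C)$ has only finitely many primitive finite subgroups, up to conjugacy. Call the $H$-action on $A$ {\it strongly primitive} if the only $H$-stable unital subalgebras of $\End_k(A_1)$ are $k$ and $\End_k(A_1)$. For a group, this says that $A_1$ is irreducible and primitive, and is not a tensor product of two smaller projective representations. The binary tetrahedral, octahedral and icosahedral groups are examples.

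\begin{theorem}\label{thm:prim}
Assume Hypothesis \ref{hyp} and \eqref{E0.2.1}, and let $l\geq1$ be the AS index of $A$. If the action is strongly primitive and has trivial homological determinant, then $\dim H\leq l\,J(c)$. Consequently, for a given field $k$ and a given Hilbert series, only finitely many Hopf algebras admit such an action, up to isomorphism.
\end{theorem}

We now compare these results with earlier work. For commutative $A$, Etingof and Walton \cite{EW1} proved that $H$ is a group algebra, so Theorem \ref{thm:main} is Jordan's theorem in that case. For global dimension two and trivial homological determinant in characteristic zero, both theorems can be read off from \cite{CKWZ}. The results of \cite{CEW,EW2} give conditions under which $H$ is a group algebra. Cuadra and Etingof \cite{CE} bound the simple {\it comodules} of a Hopf algebra with a Hopf-Galois action on a central division algebra. Their bound is in terms of the PI degree, which is unbounded among the algebras with a given Hilbert series.

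The proof first replaces the Hopf action by a group action. A general fiber of $A$ over its central invariants converts $A$ into an algebra $B$ given by a quiver with relations. A finite group $G$ acts on $B$ by outer automorphisms and permutes the vertices transitively. It is modeled on the Galois group of a Hopf coaction in \cite{Et}. The quiver has polynomial growth, so the structure theorem of Tessera and Tointon \cite{TT} applies; that theorem rests on the work of Trofimov \cite{Tr} and of Breuillard, Green and Tao \cite{BGT}.

This controls $G$ only modulo the elements that move each vertex a bounded distance. Such elements can form a very large group, as they do in a wreath product. The main step is to bound the number of its generators. For this we prove a finite generation theorem for division algebras (Proposition \ref{prop:fg}), which extends the $\mathbb N$- and $\Z$-graded results of Artin and Stafford \cite[Theorem 1.15]{AS} and of Bell and Rogalski \cite{BR}. The dimension doubling used there is the idea of Artin and Stafford. Reduction modulo primes is used as in \cite{CEW,EW2}, and the classical theorem of Jordan is one of our inputs.

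Our constant $J(c)$ is not effective, and we have not been able to remove condition (iii).

\begin{question}
Does Theorem \ref{thm:main} hold without Hypothesis \ref{hyp}(iii)? What is the best value of $J(c)$?
\end{question}

Section \ref{sec1} collects the results that we quote. In Section \ref{sec2} we construct $B$ and $G$. Section \ref{sec3} is independent of Hopf algebras and treats division categories of polynomial growth. Theorems \ref{thm:main} and \ref{thm:prim} are proved in Section \ref{sec4}, and examples are given in Section \ref{sec5}.

Throughout, $\otimes$ means $\otimes_k$ and $V$ denotes $A_1$. We assume that $V\neq0$, since otherwise $H=k$. A quantity is called {\it bounded} if it is bounded by a function of $c$.

\section{Background Material}\label{sec1}

We refer to \cite{Mo} for Hopf algebras and to \cite{EGNO} for tensor categories.

\subsection{Regular algebras}

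A noetherian connected graded algebra $A$ is {\it AS regular} if it has finite global dimension $d$ and, on both sides, $\Ext^i_A(k,A)$ vanishes for $i\neq d$ and is $k(l)$ for $i=d$. The integer $l$ is the {\it AS index}. The space $\Tor^A_d(k,k)$ is one-dimensional and lies in degree $l$, and $l$ is the degree of the polynomial inverse to the Hilbert series.

\begin{theorem}\label{thm:PI}\
\begin{enumerate}
\item[(a)] \cite[Theorem 1.1, Corollary 1.2]{SZ} A noetherian PI AS regular algebra of global dimension $d$ is a domain of Gelfand-Kirillov dimension $d$. It is a maximal order and a finite module over its center. Hence its center is an integrally closed affine domain.
\item[(b)] \cite[Theorem 5.3]{BH} Let $B$ be an algebra of finite global dimension that is a finite module over an affine central subalgebra. If all simple $B$-modules have the same projective dimension, then $B$ is a finite direct product of prime rings.
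\end{enumerate}
\end{theorem}

\subsection{Hopf actions}

Let $H$ be semisimple and cosemisimple. Then $S^2=Id$ and $\dim H\neq0$ in $k$ \cite{EG1}, and the integral $\Lambda\in H$ with $\epsilon(\Lambda)=1$ is cocommutative. Let $\mc C$ be the tensor category of finite dimensional $H$-modules.

The action on $A$ is {\it inner-faithful} if no nonzero Hopf ideal annihilates $A$. As $V$ generates $A$, this means that every simple $H$-module occurs in some $V^{\otimes m}$. The homological determinant is {\it trivial} if $H$ acts trivially on $\Ext_A^d(k,k)$, or equivalently on $\Tor^A_d(k,k)$. By the bar resolution, the latter is a subquotient of a direct sum of copies of $V^{\otimes l}$. So trivial homological determinant implies that
\begin{equation}\label{E1.1.1}\tag{E1.1.1}
V^{\otimes l}\text{ contains the trivial $H$-module.}
\end{equation}

An $H$-module algebra is {\it $H$-simple} if it is nonzero and has no proper nonzero $H$-stable ideal.

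\begin{theorem}\label{thm:Hopf}\
\begin{enumerate}
\item[(a)] \cite[Theorem 3.1]{Et} Let $A$ be an $H$-module algebra that is a domain and a finite module over its center $Z(A)$. If $Z(A)$ is integrally closed, then it is integral over $Z(A)\cap A^H$.
\item[(b)] \cite[Theorem 0.5]{SVO} If $P$ is a finite dimensional $H$-simple algebra, then $P\#H$ is semisimple.
\item[(c)] \cite[Proposition 7.11.1, Theorem 7.12.11, Corollary 7.16.7]{EGNO} Let $P$ be an algebra in $\mc C$. Let $\mc M$ be the category of right $P$-modules in $\mc C$, and let $\mc D$ be the category of $P$-bimodules in $\mc C$, which acts on $\mc M$ by $\otimes_P$. Suppose that $\mc M$ is semisimple and indecomposable over $\mc C$. Then $X\mapsto X\otimes-$ is an equivalence from $\mc C$ to the category of $\mc D$-module endofunctors of $\mc M$, and $\mc D$ has Frobenius-Perron dimension $\dim H$.
\end{enumerate}
\end{theorem}

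\subsection{Reduction modulo primes}

The following notion is adapted from \cite{EW2}.

\begin{definition}\label{def:red}
Let $\ch k=0$. We say that $A$ has {\it PI reductions} if there are a finitely generated subring $R\subset k$ and a graded $R$-subalgebra $A_R\subset A$, generated in degree one, such that
\begin{enumerate}
\item[(i)] each component of $A_R$ is a finite free $R$-module, and $A_R\otimes_Rk=A$;
\item[(ii)] $A_R\otimes_R\overline{R/\mathfrak p}$ is noetherian, PI and AS regular for a Zariski dense set of maximal ideals $\mathfrak p$ of $R$.
\end{enumerate}
\end{definition}

For the quantum algebras named in the introduction, (ii) holds because the parameters become roots of unity. For Sklyanin algebras it holds because the automorphism of the elliptic curve acquires finite order \cite{ATV}. Enveloping algebras of finite dimensional Lie algebras are PI in every positive characteristic.

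\begin{lemma}\label{lem:red}
Assume Hypothesis \ref{hyp}, with $A$ having PI reductions. Then there is a pair $(A',H')$ satisfying Hypothesis \ref{hyp} over a field of positive characteristic, such that $A'$ is PI with the same Hilbert series as $A$, and $H'$ has the same matrix block sizes as $H$. We can arrange that strong primitivity and \eqref{E1.1.1} pass from $(A,H)$ to $(A',H')$.
\end{lemma}

\begin{proof}
Choose a basis of matrix units for $H$ and an $R$-basis of $(A_R)_1$. Let $R'\subset k$ be a finitely generated $R$-algebra containing the structure constants of $H$, those of its action on $V$, and the coordinates of the normalized integral of $H^*$. The resulting Hopf order of $H$ acts on $A_R\otimes_RR'\subset A$, since this algebra is generated in degree one. All its reductions are semisimple and cosemisimple, with the same block sizes as $H$.

For some $M$, the module $\bigoplus_{m\leq M}V^{\otimes m}$ is faithful. This remains true over a nonempty open subset of $\Spec R'$, and so does the nonvanishing of $\Lambda$ on $V^{\otimes l}$. The stable unital subalgebras of $\End(V)$ of a given dimension form a closed subscheme of a Grassmannian over $R'$. If this subscheme has no $k$-points, it is empty over a nonempty open subset of $\Spec R'$.

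The image in $\Spec R$ of the intersection of these open sets contains a nonempty open set, hence a maximal ideal as in Definition \ref{def:red}(ii). Reduce at a closed point of the intersection lying over it.
\end{proof}

\subsection{Finite linear groups and transitive graphs}

We use Jordan's theorem in the following form. In positive characteristic it follows by lifting representations to characteristic zero.

\begin{theorem}\label{thm:Jordan}
There is a function $j(n)$ such that every finite subgroup of $GL_n(k)$ whose order is nonzero in $k$ has an abelian normal subgroup of index at most $j(n)$.
\end{theorem}

Such a group is therefore generated by at most $n+\log_2j(n)$ elements. Passing to preimages in $SL_n(k)$, we also see that a finite subgroup of $PGL_n(k)$ whose order is nonzero in $k$ has a subgroup of index at most $j(n)$ with abelian preimage in $GL_n(k)$.

For a vertex-transitive graph, let $\beta(n)$ be the number of vertices in a ball of radius $n$.

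\begin{theorem}\label{thm:TT} \cite[Corollary 2.4]{TT}
For every $e\geq0$ there are constants $n_0(e)$ and $C(e)$ with the following property. Let a group $\mc G$ act vertex-transitively on a connected locally finite graph, and suppose that $\beta(n)\leq n^e\beta(1)$ for some $n\geq n_0(e)$. Then $\mc G$ has a normal subgroup $N$, containing the kernel of the action, such that
\begin{enumerate}
\item[(a)] the $N$-orbits, called {\it blocks}, have diameter at most $n$;
\item[(b)] $\mc G/N$ acts on the set of blocks with stabilizers of order at most $C(e)$;
\item[(c)] $\mc G/N$ has a nilpotent normal subgroup whose index, class and number of generators are at most $C(e)$.
\end{enumerate}
\end{theorem}

By (c), every subgroup of $\mc G/N$ is generated by a number of elements that is bounded in terms of $e$.

\section{From Hopf actions to group actions}\label{sec2}

In this section we assume Hypothesis \ref{hyp} with $A$ PI, and let $d$ be the global dimension of $A$. Put $Z=Z(A)\cap A^H$. By Theorems \ref{thm:PI}(a) and \ref{thm:Hopf}(a), $Z$ is an affine graded domain and $A$ is a finite $Z$-module.

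\begin{lemma}\label{lem:fiber}
There is a maximal ideal $\fm$ of $Z$ such that $A_\fm$ is free over $Z_\fm$ and $P:=A/\fm A$ is $H$-simple.
\end{lemma}

\begin{proof}
Let $F$ be the fraction field of $Z$. Then $D=A\otimes_ZF$ is a finite dimensional division algebra over $F$, and $Z(D)\cap D^H=F$. Consider the $F$-algebra of operators on $D$ generated by $H$ and by the left and right multiplications. Over it, $D$ is a simple module with endomorphism ring $F$. By the density theorem, this algebra is $\End_F(D)$.

Hence, for some nonzero $z\in Z$, the module $A[z^{-1}]$ is free over $Z[z^{-1}]$, and its endomorphism ring is generated by $H$ and the left and right multiplications. Any maximal ideal not containing $z$ will do.
\end{proof}

Fix $\fm$ and $P$, and define $\mc M$ and $\mc D$ as in Theorem \ref{thm:Hopf}(c).

\begin{lemma}\label{lem:ss}
The categories $\mc M$ and $\mc D$ are semisimple, and $\mc M$ is indecomposable over $\mc C$.
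\end{lemma}

\begin{proof}
The algebra $P\#H$ is semisimple by Theorem \ref{thm:Hopf}(b). By Maschke's theorem, so is $(P\#H)\#H^*$, which is a matrix algebra over $P$ \cite[Theorem 7.4.2, Corollary 9.4.3]{Mo}. Thus $P$ is semisimple, and every surjection in $\mc M$ or $\mc D$ has a section $f$ that is $P$-linear or $P$-bilinear, respectively. The map
$$v\longmapsto\sum\Lambda_1f(S(\Lambda_2)v)=\sum\Lambda_2f(S^{-1}(\Lambda_1)v)$$
is an $H$-linear section. The first formula shows that it is right $P$-linear when $f$ is, and the second that it is left $P$-linear when $f$ is.

A decomposition of $\mc M$ over $\mc C$ splits $P$ into two $H$-stable ideals. One of them is zero. Since every object of $\mc M$ is a quotient of some $X\otimes P$, the decomposition is trivial.
\end{proof}

Let $\Omega$ be a set of representatives of the simple objects of $\mc M$; it is finite. For an $H$-module $X$ put
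$$X(x,y)=\Hom_{\mc M}(x,X\otimes y),\qquad \Phi(X)=\bigoplus_{x,y\in\Omega}X(x,y).$$
Composition gives isomorphisms $\bigoplus_yX(x,y)\otimes X'(y,z)\cong(X\otimes X')(x,z)$. So $\Phi$ is an exact monoidal functor to bimodules over $k^\Omega=\bigoplus_xke_x$, with $e_x\Phi(X)e_y=X(x,y)$. In particular,
$$B:=\Phi(A)$$
is a graded algebra, generated by $B_0=k^\Omega$ and $B_1=\Phi(V)$.

Left $\Phi(P)$-modules of finite dimension are the same as left $P$-modules in $\mc M$, that is, objects of $\mc D$. The module corresponding to $W\in\mc D$ is $\bigoplus_x\Hom_{\mc M}(x,W)$. Hence $B/\fm B=\Phi(P)$ is semisimple.

The decomposition $A=\bigoplus_X\Hom_H(X,A)\otimes X$, with $X$ running over the simple $H$-modules, gives
\begin{equation}\label{E2.2.1}\tag{E2.2.1}
B=\bigoplus_X\Hom_H(X,A)\otimes\Phi(X).
\end{equation}
So $B$ is a finite torsion-free module over the central subalgebra $Z$, and $B_\fm$ is free over $Z_\fm$.

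Give $\Omega$ the structure of a quiver, with an arrow $x\to y$ when $V(x,y)\neq0$. This quiver is connected, because $\mc M$ is indecomposable and every simple $H$-module occurs in a tensor power of $V$.

\begin{lemma}\label{lem:prime}
The algebra $B$ is prime and has global dimension $d$.
\end{lemma}

\begin{proof}
The minimal free resolution of $k$ over $A$ can be chosen $H$-equivariantly, with terms $A\otimes\Tor^A_i(k,k)$. Applying $\Phi$ gives a projective resolution of $B_0$ of length $d$. So $B$ has global dimension at most $d$.

Let $R\subset Z$ be a graded Noether normalization; it is a polynomial ring in $d$ variables. By AS regularity $A$ has depth $d$, so it is free over $R$. By \eqref{E2.2.1}, $B$ is also free over $R$. A simple $B$-module is finite dimensional, so it has projective dimension $d$ over $R$, and therefore exactly $d$ over $B$. By Theorem \ref{thm:PI}(b), $B$ is a product of prime rings. Its central idempotents lie in $B_0$, and the quiver is connected. So $B$ is prime.
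\end{proof}

\begin{lemma}\label{lem:pointed}
Every simple object of $\mc D$ is obtained from $P$ by twisting one of the two actions by an $H$-linear algebra automorphism. In particular, it is invertible. Non-isomorphic simple $B/\fm B$-modules have distinct central characters on $Z(B)$.
\end{lemma}

\begin{proof}
Since $B/\fm B$ is semisimple, $B_\fm$ is separable over $Z_\fm$, and hence is Azumaya over its center \cite[Theorems II.7.1 and II.3.8]{DI}. This gives the last assertion.

The center of $B_\fm$ is a domain by Lemma \ref{lem:prime}, so the projective modules $B_\fm$ and $e_xB_\fm$ have constant rank over it. For any simple $B/\fm B$-module $U$, these ranks are $(\dim U)^2$ and $\dim e_xU\cdot\dim U$. So $\dim e_xU$ does not depend on $U$. This says that all simple objects of $\mc D$ become isomorphic in $\mc M$.

One of these simple objects is $P$. So any simple $W\in\mc D$ is free as a right $P$-module on an $H$-invariant element $w$. The equation $pw=w\theta(p)$ defines an $H$-linear algebra endomorphism $\theta$ of $P$. It is injective because $P$ is $H$-simple, and so it is bijective.
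\end{proof}

Let $G$ be the group of isomorphism classes of simple objects of $\mc D$. It acts on $\mc M$ by $\mc C$-module autoequivalences, and so it permutes $\Omega$. For $g\in G$ and each $x\in\Omega$, choose an isomorphism from the image of $x$ under $g$ to its representative $gx\in\Omega$. These choices give isomorphisms $X(x,y)\to X(gx,gy)$ that are natural in $X$ and compatible with tensor products. Two systems of choices differ by an element $\lambda$ of the torus $T=(k^\times)^\Omega/k^\times$, which acts on $X(x,y)$ by $\lambda_x\lambda_y^{-1}$. Allowing all choices, we obtain an extension
$$1\to T\to\wh G\to G\to1$$
that acts on $\Phi$ by monoidal automorphisms. In particular, $\wh G$ acts on the graded algebra $B$, and $T$ acts by inner automorphisms.

For a subgroup $K\leq G$, write $\wh K$ for its preimage in $\wh G$. Fix $x_0\in\Omega$, and let $L\leq G$ be its stabilizer.

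\begin{proposition}\label{prop:group}\
\begin{enumerate}
\item[(a)] The group $G$ has order $\dim H$, is transitive on $\Omega$, and acts faithfully on $Z(B)$.
\item[(b)] For $X\in\mc C$ and $x\in\Omega$ we have $\dim e_x\Phi(X)=\dim\Phi(X)e_x=\dim X$.
\item[(c)] Every $\wh G$-stable subbimodule of $\Phi(X)$ comes from a submodule of $X$. If $X$ is simple, then $e_{x_0}\Phi(X)$ is an irreducible representation of $\wh L$, and this representation determines $X$.
\item[(d)] Let $Q_{gr}$ be obtained from $B$ by inverting the nonzero homogeneous elements of $Z$. Every nonzero homogeneous element of $e_xQ_{gr}e_y$ has an inverse in $e_yQ_{gr}e_x$.
\end{enumerate}
\end{proposition}

\begin{proof}
By Lemmas \ref{lem:ss} and \ref{lem:pointed}, a $\mc D$-module endofunctor of $\mc M$ is the same as a $k^\Omega$-bimodule with a compatible action of $\wh G$ extending that of $T$. Theorem \ref{thm:Hopf}(c) says that $\Phi$ is an equivalence onto the category of these bimodules, and that $|G|=\dim H$.

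(a) Since $\Phi(k)=k^\Omega$ is a simple object, $G$ is transitive. It permutes the simple objects of $\mc D$ freely, hence also the simple $B/\fm B$-modules. By Lemma \ref{lem:pointed}, it acts faithfully on $Z(B)$.

(b) By transitivity and Lemma \ref{lem:pointed}, all $x\in\Omega$ have the same dimension over $k$. Decomposing $X\otimes x$ gives $\dim\Phi(X)e_x=\dim X$. By transitivity, $\dim e_x\Phi(X)$ is also independent of $x$, so it has the same value.

(c) The first assertion follows from the equivalence. An equivariant bimodule is induced from its $e_{x_0}$-part, regarded as a representation of $\wh L$. The right $k^\Omega$-structure on that part is recovered from the weights of $T$. This gives the second assertion.

(d) The ring $Q_{gr}$ is graded simple and graded artinian. By transitivity, the modules $Q_{gr}e_x$ all have the same graded length $\rho$. A graded simple $Q_{gr}$-module is the localization of a finitely generated graded $B$-module. The latter has a finite resolution by finite sums of shifts of the $Be_x$. So $\rho$ divides $1$, and Schur's lemma applies.
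\end{proof}

\section{Division categories of polynomial growth}\label{sec3}

A {\it division category} is a $k$-linear category whose identity morphisms are nonzero and whose nonzero morphisms are invertible. We compose morphisms from left to right. Let $Q$ be a division category and $W$ a set of its objects. We write $Q|_W$ for the full subcategory on $W$. If $\mc S$ is a family of morphisms between objects of $W$, then $\langle\mc S\rangle$ is the smallest division subcategory with object set $W$ that contains $\mc S$.

\begin{lemma}\label{lem:transport}
Let $\mc E$ be a division subcategory of $Q$. For each $y\in W$, let $a_y$ be a nonzero morphism from some object of $\mc E$ to $y$.
\begin{enumerate}
\item[(a)] If $a_ysa_z^{-1}\in\mc E$ for all $s\colon y\to z$ in $\mc S$, then the same holds for all $s$ in $\langle\mc S\rangle$.
\item[(b)] The hypothesis of {\rm(a)} holds if there are nonzero morphisms $b_y$ with source $y$ such that all $a_yb_y$, and all $a_ysb_z$ with $s\in\mc S$, belong to $\mc E$.
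\item[(c)] The division algebra $\langle\mc S\rangle(y,y)$ is generated by the endomorphisms of $y$ that are products of nonzero members of $\mc S$ and their inverses. If $W$ is finite and $\mc S$ spans a finite dimensional space, then finitely many such products suffice.
\end{enumerate}
\end{lemma}

\begin{proof}
The morphisms $s$ with $a_ysa_z^{-1}\in\mc E$ form a division subcategory, which proves (a). For (b), note that $a_ysa_z^{-1}=(a_ysb_z)(a_zb_z)^{-1}$. For (c), apply (a) to the connected component of $y$, taking the $a_z$ along a spanning tree rooted at $y$.
\end{proof}

\begin{definition}\label{def:system}
A {\it $c$-system} over a field $k$ consists of a division category $Q$ with object set $Y$ and all $Q(y,z)\neq0$, a function $\tau\colon Y\to\Z$, subspaces $V(y,z)\subset Q(y,z)$, and a group $\mc G$ acting $k$-linearly on $Q$. We write $B(y,z)$ for the span of the products of elements of $V$ from $y$ to $z$, including the empty product. We call $\tau(z)-\tau(y)$ the {\it degree} of its elements. The following conditions are required.
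\begin{enumerate}
\item[(i)] $V\neq0$, $Q=\langle V\rangle$, and $V(y,z)=0$ unless $\tau(z)=\tau(y)+1$.
\item[(ii)] $\mc G$ preserves $V$ and is transitive on $Y$.
\item[(iii)] For all $y\in Y$ and $m\geq0$,
$$\sum_{\tau(z)=\tau(y)+m}\dim B(y,z)\leq(m+1)^c,\qquad\sum_{\tau(z)=\tau(y)-m}\dim B(z,y)\leq(m+1)^c.$$
\end{enumerate}
\end{definition}

We regard $Y$ as a graph, joining $y$ and $z$ when $V(y,z)\neq0$. It is connected and locally finite, and $\mc G$ changes $\tau$ by translations. Fix a base vertex $o$. A {\it path} along a walk in $Y$ is a product of factors $u^{\pm1}$, with $0\neq u\in V$, one for each step of the walk. A {\it loop} is a path along a closed walk. The axioms are unchanged on passing to the opposite category and replacing $\tau$ by $-\tau$.

\subsection{Growth of the graph}

\begin{lemma}\label{lem:growth}
There is $e=e(c)$ such that, in every $c$-system, $\beta(m)\leq m^e$ for all $m\geq2$.
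\end{lemma}

\begin{proof}
Let $h(m)$ be the first sum in Definition \ref{def:system}(iii). It is independent of $y$, positive and nondecreasing. Fix $m\geq2$. We claim that
$$h(D+2m)<(1+1/m)\,h(D)$$
for some $0\leq D\leq2Cm^3$, where $C$ is a bounded integer. Otherwise, applying the opposite inequality $Cm^2$ times gives $2^{Cm}\leq h(2Cm^3)\leq(2Cm^3+1)^c$. This fails for all $m\geq2$ once $C$ is large in terms of $c$.

Let $y_0,\dots,y_j$ be a walk with $j\leq m$. Choose a path along it, and let $w_i\in Q(y_0,y_i)$ be the product of its first $i$ factors. Put
$$W_i=\bigoplus_{\tau(z)=\tau(y_0)+D+m}w_iB(y_i,z)\ \subset\ \bigoplus_zQ(y_0,z).$$
Of any two consecutive spaces $W_i$, one contains the other. All their dimensions lie between $h(D)$ and $h(D+2m)$. So $\bigcap_iW_i$ has codimension less than $h(D)$ in $W_0$, and is nonzero. Hence there is a vertex $z$, with $\tau(z)=\tau(y_0)+D+m$, such that $B(y_0,z)$ and $B(y_j,z)$ are both nonzero. Counting first $z$ and then $y_j$ gives $\beta(m)\leq(D+2m+1)^{2c+1}$.
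\end{proof}

From now on, put $n=\max(2,\lceil n_0(e)\rceil)$, a bounded number. For each $c$-system, fix a normal subgroup $N\leq\mc G$ as in Theorem \ref{thm:TT}, applied with this $n$. The blocks have bounded size. As they are finite, $N$ preserves $\tau$.

\subsection{Finite generation}

\begin{lemma}\label{lem:window}
Let $\mc G'\leq\mc G$, and let $\chi\colon\mc G'\to\Z$ be a surjective homomorphism that vanishes on the stabilizer of $o$. Define layers $Y_j=\{go\mid g\in\mc G',\ \chi(g)=j\}$. Fix $m$, and let $U$ be the family of all morphisms of $B$ of degree at most $m$ from some $Y_j$ to $Y_{j+1}$. Suppose that $U\neq0$. Then, for some $s$, the restriction of $\langle U\rangle$ to $Y_0\cup\dots\cup Y_s$ is generated by the members of $U$ between these layers.
\end{lemma}

\begin{proof}
Let $\mc E[a,b]$ be generated by the members of $U$ between the layers $Y_a,\dots,Y_b$. We claim that, for some $j\geq0$,
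\begin{equation}\label{E3.4.1}\tag{E3.4.1}
u'u^{-1}\in\mc E[0,j]\quad\text{for all nonzero $u,u'\in U$ with a common target in $Y_{j+1}$.}
\end{equation}
For $w\in Y_0$ and $z\in Y_j$, let $U^j(w,z)\subset B(w,z)$ be the span of the products of $j$ members of $U$. Since $\ker\chi$ is transitive on each layer, $f_j=\sum_w\dim U^j(w,z)$ does not depend on $z$. We have $f_0=1$, and $f_j\leq(mj+1)^{c+1}$.

Suppose that \eqref{E3.4.1} fails for $u\colon y\to z$ and $u'\colon y'\to z$. Then the sum $U^j(w,y)u+U^j(w,y')u'$ is direct for each $w$. Indeed, an equality $pu=p'u'\neq0$ would give $u'u^{-1}=p'^{-1}p\in\mc E[0,j]$. So $f_{j+1}\geq2f_j$. This cannot happen for every $j$, which proves the claim.

Fix such a $j$, and let $b-a\geq j$. Take $a_y=1$ on the layers $Y_a,\dots,Y_b$, and take $a_z$ to be a nonzero member of $U$ for $z\in Y_{b+1}$. By a translate of \eqref{E3.4.1} and Lemma \ref{lem:transport}(a), the restriction of $\mc E[a,b+1]$ to $Y_a\cup\dots\cup Y_b$ is $\mc E[a,b]$. By symmetry, the same is true of $\mc E[a-1,b]$ when $b-a$ is large enough. So, for large $s$, every $\mc E[-i,s+i]$ restricts to $\mc E[0,s]$. The union of these categories is $\langle U\rangle$.
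\end{proof}

\begin{proposition}\label{prop:fg}
In every $c$-system, $Q(o,o)$ is finitely generated as a division algebra over $k$.
\end{proposition}

\begin{proof}
Call $W\subset Y$ {\it good} if, for some $m$, the category $Q|_W$ is generated by the morphisms of $B$ of degree at most $m$ between vertices of $W$. Thus $Y$ is good. We use the following consequence of Lemma \ref{lem:transport}(a,b), in which $a_y=b_y=1$ for $y\in W'$.
\begin{enumerate}
\item[($*$)] Let $W$ be good and $W'\subset W$. Suppose that, for some $m$, each $y\in W$ receives a nonzero morphism of $B$ of degree at most $m$ from $W'$, and sends one to $W'$. Then $W'$ is good.
\end{enumerate}
For a subgroup $\Delta\leq\mc G/N$, let $\mc G_\Delta$ be its preimage in $\mc G$, and put $Y_\Delta=\mc G_\Delta o$.

\smallskip
\noindent\underline{Step 1}: {\it $Y_\Delta$ is good for some nontrivial finitely generated torsion-free nilpotent $\Delta$.}
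The group $\mc G/N$ is infinite, finitely generated and virtually nilpotent. So it has a torsion-free nilpotent normal subgroup $\Delta$ of finite index. The orbits of $\mc G_\Delta$ form a finite connected vertex-transitive directed graph, and such a graph is strongly connected. Lifting its directed walks, we see that ($*$) applies to $Y_\Delta\subset Y$.

For any $\Delta$ as in Step 1, the action on blocks is free by Theorem \ref{thm:TT}(b). So $go\mapsto gN$ defines a map $p\colon Y_\Delta\to\Delta$, whose fibers are blocks. Define the {\it jump} of a morphism $y\to z$ to be $p(y)^{-1}p(z)$. Let $m$ be as in the definition of goodness, and let $\Sigma$ be the set of jumps of nonzero morphisms of $B$ of degree at most $m$ in $Y_\Delta$. This set is finite and generates $\Delta$. By transitivity, each vertex of $Y_\Delta$ is both the source and the target of such a morphism with any prescribed jump in $\Sigma$.

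\smallskip
\noindent\underline{Step 2}: {\it We may take $\Delta\cong\Z$.}
Suppose that $\Delta$ is not cyclic. Then its abelianization has rank at least two. So there is a surjection $\chi\colon\Delta\to\Z$ that takes both positive and negative values on $\Sigma$. Hence $\chi(\Sigma)$ generates $\Z$ as a semigroup. Form the layers $Y_j$ of $Y_\Delta$ using $\chi$. For each $i\in\Z$ there is $m_i$ such that every vertex is the source, and the target, of a nonzero morphism of $B$ of degree at most $m_i$ that raises the layer by $i$.

Let $U$ be as in Lemma \ref{lem:window}, with a large bound on the degree. We claim that $U$ generates $Q|_{Y_\Delta}$. Let $f$ be one of the given generators, or one of the morphisms just described for an $i$ in a fixed finite range, and suppose that $f$ raises the layer by $i$. If $i\leq1$, multiplying $f$ by $1-i$ nonzero members of $U$ of degree at most $m_1$ gives a member of $U$. So $f\in\langle U\rangle$. If $i>1$, multiply $f$ by a nonzero morphism of degree at most $m_{1-i}$ that raises the layer by $1-i$. That morphism lies in $\langle U\rangle$ by the first case, and the product lies in $U$. This proves the claim.

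By Lemma \ref{lem:window}, $Y_0\cup\dots\cup Y_s$ is good for some $s$. By ($*$), so is $Y_0=Y_{\ker\chi}$. The group $\ker\chi$ is nontrivial and has smaller Hirsch length. Repeating the argument, we reach $\Delta\cong\Z$.

\smallskip
\noindent\underline{Step 3}: {\it The case $\Delta=\Z$.}
The layers $Y_j=p^{-1}(j)$ are now finite, and $\tau$ is a nonconstant affine function of $j$. Choose the identification $\Delta=\Z$ so that this function is increasing. Then the nonzero elements of $\Sigma$ are positive and generate $\Z$. So there is $i_0\geq1$ such that each vertex is the source, and the target, of a nonzero morphism of $B$ of any jump $i\geq i_0$.

Choose $g\in\mc G_\Delta$ and $0\neq t\in B(o,go)$ of jump $\nu>0$. Define $t_j\in Q(o,g^jo)$ for $j\in\Z$ by $t_1=t$ and $t_{i+j}=t_ig^i(t_j)$. Then $t_j\in B$ for $j\geq0$. The automorphism $\sigma(f)=t\,g(f)\,t^{-1}$ of $Q(o,o)$ satisfies $\sigma^j(f)=t_jg^j(f)t_j^{-1}$.

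For each $y\in Y_0\cup\dots\cup Y_{\nu-1}$ choose $0\neq a_y\in Q(o,y)$, with $a_o=1$, and put $a_{g^jy}=t_jg^j(a_y)$. The generators of $Q|_{Y_\Delta}$ lie in the $g$-translates of finitely many finite dimensional spaces. So Lemma \ref{lem:transport}(a) gives a finite set $F\subset Q(o,o)$ such that $\bigcup_{j\in\Z}\sigma^j(F)$ generates $Q(o,o)$. For some $w$, the set $F$ lies in the category generated by the morphisms of $B$ within $W=Y_{-w}\cup\dots\cup Y_w$.

Choose integers $q$ and $M$ with $\nu q-w\geq i_0$ and $\nu M-(\nu q+w)\geq i_0$. Let $U$ consist of all morphisms of $B$ from some $Y_{\nu Mj}$ to $Y_{\nu M(j+1)}$, and put $E=\langle U\rangle(o,o)$. By Lemma \ref{lem:window}, applied to $\mc G_{\nu M\Z}$, and by Lemma \ref{lem:transport}(c), $E$ is finitely generated. Since $t_M\in U$, we have $\sigma^M(E)=E$.

Each vertex of $g^qW$ receives a nonzero morphism of $B$ from $Y_0$, which for $g^qo$ we take to be $t_q$. Each also sends one to $Y_{\nu M}$. Lemma \ref{lem:transport}(a,b) now gives $\sigma^q(F)=t_qg^q(F)t_q^{-1}\subset E$. Therefore $Q(o,o)$ is generated by $E,\sigma(E),\dots,\sigma^{M-1}(E)$.
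\end{proof}

\subsection{Uniform bounds}

Let $D_r(y)\subset Q(y,y)$ be the division subalgebra generated by the loops at $y$ that stay in the ball of radius $r$ about $y$. As in Lemma \ref{lem:transport}(c), it is generated by finitely many such loops, whose number is bounded in terms of $c$ and $r$.

\begin{lemma}\label{lem:uniform}
There is a bounded $r_1$ such that every $c$-system, over any field, satisfies $D_{r+1}(o)=D_r(o)$ for some $r$ with $2n+2\leq r\leq r_1$.
\end{lemma}

\begin{proof}
Otherwise, for each $i$ there is a $c$-system $Q_i$, over a field $k_i$, in which $D_{r+1}(o_i)\neq D_r(o_i)$ for $2n+2\leq r\leq i$. Normalize $\tau(o_i)=0$, and take the ultraproduct over a nonprincipal ultrafilter. It is a division category over the ultraproduct $\mathbf k$ of the $k_i$.

Let $Y$ be the set of its objects at finite distance from $o=(o_i)$. Let $V$ be the ultraproduct of the $V_i$, restricted to $Y$, and put $Q=\langle V\rangle$. Let $\mc G$ consist of the elements of the ultraproduct of the $\mc G_i$ that preserve $Y$. These data form a $c$-system over $\mathbf k$. Each ball in it, together with bases of its spaces $V(y,z)$, is represented in $Q_i$ for almost all $i$.

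By Proposition \ref{prop:fg}, $Q(o,o)=\bigcup_rD_r(o)$ is finitely generated. So $D_{r+1}(o)=D_r(o)$ for some $r\geq2n+2$. Choose the finitely many generating loops of these two algebras using spanning trees and bases. Their representatives generate $D_{r+1}(o_i)$ and $D_r(o_i)$ for almost all $i$. Each generator of $D_{r+1}(o)$ is a rational expression over $\mathbf k$ in the generators of $D_r(o)$. These finitely many identities hold in $Q_i$ for almost all $i$, a contradiction.
\end{proof}

\begin{proposition}\label{prop:rank}
Consider a $c$-system over an algebraically closed field. Let $F$ be a finite group of automorphisms of $Q(o,o)$, each induced by an element of $N$ fixing $o$. If $F$ acts trivially on $D_{r_1}(o)$, then $F$ is generated by a bounded number of elements.
\end{proposition}

\begin{proof}
Take $r$ as in Lemma \ref{lem:uniform}. By transitivity, $D(y):=D_r(y)$ equals $D_{r+1}(y)$ for every $y$. If $0\neq u\in V(y,z)$, then $uD(z)u^{-1}\subset D_{r+1}(y)$ and $u^{-1}D(y)u\subset D_{r+1}(z)$. Thus $uD(z)u^{-1}=D(y)$.

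For a walk $w$ starting at $y$, put $[w]=D(y)^\times p$, where $p$ is a path along $w$. This coset does not depend on $p$, because $u'u^{-1}\in D(y)$ for all nonzero $u,u'\in V(y,z)$. It satisfies $[ww']=[w][w']$, and $[w]=D(y)^\times$ when $w$ is closed of length at most $2n+2$.

Let $\mc Y$ be the complex obtained from $Y$ by attaching a $2$-cell along each closed walk of length at most $2n+2$, and let $\pi=\pi_1(\mc Y,o)$. We have shown that $[w]$ depends only on the homotopy class of $w$ in $\mc Y$.

Let $f\in F$ be induced by $h\in N$, and let $t$ be a loop at $o$ along a walk $w$. Since $h$ moves every vertex a distance at most $n$, the walks $w$ and $h(w)$ are homotopic in $\mc Y$. So $f(t)=\lambda t$ with $\lambda\in D(o)^\times$. Then $f^j(t)=\lambda^jt$, so $\lambda$ is a root of unity. As $k$ is algebraically closed and $D(o)$ is a division algebra, $\lambda\in k^\times$. This scalar depends only on $f$ and the class of $w$, and it is multiplicative in both. Since the loops generate $Q(o,o)$, we obtain an embedding
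$$F\hookrightarrow\Hom(\pi,k^\times).$$

It remains to bound the number of generators of $\pi$. Let $\widetilde Y$ be the $1$-skeleton of the universal cover of $\mc Y$. The lifts of the elements of $\mc G$ form a transitive group $\widetilde{\mc G}$ of automorphisms of $\widetilde Y$, which contains $\pi$. Balls of radius at most $n$ in $\widetilde Y$ map bijectively onto those in $Y$. So Theorem \ref{thm:TT} applies to $\widetilde Y$ with the same $e$ and $n$, and gives a normal subgroup $\widetilde N$ with orbits of bounded size. Since $\pi$ acts freely, $\pi\cap\widetilde N$ has bounded order. The quotient $\pi/(\pi\cap\widetilde N)$ is a subgroup of $\widetilde{\mc G}/\widetilde N$, so it has a bounded number of generators.
\end{proof}

\section{Proof of the main results}\label{sec4}

Both main theorems follow from the next result, in which we use the notation of Section \ref{sec2}.

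\begin{theorem}\label{thm:core}
Assume Hypothesis \ref{hyp} with $A$ PI, and assume \eqref{E0.2.1}. Then $G$ has a normal subgroup $N_0$ such that
\begin{enumerate}
\item[(a)] $N_0$ acts trivially on $\Omega$, and $\wh N_0$ acts on $\Phi(V)$ by commuting operators;
\item[(b)] $[L:N_0]\leq J(c)$, where $J(c)$ depends only on $c$.
\end{enumerate}
\end{theorem}

\begin{proof}
Define a category with object set $\Omega\times\Z$ by taking $(e_xQ_{gr}e_y)_{j-i}$ as the morphisms from $(x,i)$ to $(y,j)$. By Proposition \ref{prop:group}(d), it is a division category. The spaces $V(x,y)$ give morphisms from $(x,i)$ to $(y,i+1)$, and so define a graph on $\Omega\times\Z$.

Let $Y$ be the component of $o=(x_0,0)$, let $Q=\langle V\rangle$ on $Y$, and let $\tau$ be the second coordinate. Let $\mc G$ be the stabilizer of $Y$ in $\wh G\times\Z$. By Proposition \ref{prop:group}(a,b), applied to the modules $A_m$, these data form a $c$-system. The stabilizer of $o$ is $\wh L$. Since the quiver $\Omega$ is connected, $Y$ maps onto $\Omega$, every arrow of $\Omega$ lifts to $Y$, and $\mc G$ maps onto $\wh G$.

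The subgroup $N$ contains $T$ and preserves $\tau$. So $K=N/T$ is a normal subgroup of $G$. Put $E=K\cap L$. By Theorem \ref{thm:TT}(a,b), the indices $[K:E]$ and $[L:E]$ are bounded. The order of $G$ is nonzero in $k$, so Theorem \ref{thm:Jordan} applies to its linear subquotients.

We claim that $K$ has a bounded number of generators. The torus $T$ acts trivially on $Y$ and on $Q(o,o)$, so $E$ acts on both. Let $\mathbf B$ be the ball of radius $r_1$ about $o$; it has bounded size. Define subgroups
$$K\supset E_1\supset E_2\supset E_3\supset E_4$$
as follows.
\begin{enumerate}
\item[(1)] $E_1$ is the pointwise stabilizer of $\mathbf B$ in $E$. It has bounded index in $K$.
\item[(2)] $E_2$ is the kernel of $E_1\to\prod_{y,z\in\mathbf B}PGL(V(y,z))$. Then $E_1/E_2$ is a linear group of bounded dimension, so it has a bounded number of generators.
\item[(3)] $E_3$ is the kernel of the action of $E_2$ on $D_{r_1}(o)$. This algebra is generated by a bounded number of loops in $\mathbf B$, and $E_2$ multiplies each of them by scalars. So $E_2/E_3$ embeds in a torus of bounded dimension.
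\item[(4)] $E_4$ is the kernel of the action of $E_3$ on $Q(o,o)$. By Proposition \ref{prop:rank}, $E_3/E_4$ has a bounded number of generators.
\end{enumerate}
The graded fraction field of $Z(B)$ has the form $F_0[\zeta^{\pm1}]$, where $F_0$ is its degree zero part. Multiplication by $e_{x_0}$ embeds $F_0$ equivariantly in $Q(o,o)$. So $E_4$ fixes $F_0$, and it multiplies $\zeta$ by roots of unity. By Proposition \ref{prop:group}(a), $E_4$ is cyclic. This proves the claim.

Now let $y,z\in Y$ with $V(y,z)\neq0$. The subgroup of $K$ that fixes $y$ and $z$ has bounded index, and acts projectively on $V(y,z)$. This space has dimension at most $2^c$. By Theorem \ref{thm:Jordan}, $K$ therefore has a subgroup that fixes $y$ and $z$ and whose preimage in $\wh G$ acts on $V(y,z)$ by commuting operators. Its index is at most a bounded number $I$, independent of $y$ and $z$.

Let $N_0$ be the intersection of all subgroups of $K$ of index at most $I$. It is characteristic in $K$, hence normal in $G$, and it satisfies (a). By the claim, there are boundedly many homomorphisms from $K$ to the symmetric group of degree $I$. So there are boundedly many such subgroups, and $[K:N_0]$ is bounded. Finally, $N_0\leq E$ and $[L:N_0]\leq[L:E]\,[K:N_0]$, which gives (b).
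\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
By Lemma \ref{lem:red}, we may assume that $A$ is PI. A simple $H$-module $X$ embeds in some $V^{\otimes m}$. By Theorem \ref{thm:core}(a), $\wh N_0$ acts by commuting operators on $\Phi(V^{\otimes m})$, and hence on $e_{x_0}\Phi(X)$. So it fixes a line in this space. The line has at most $[L:N_0]$ translates under $\wh L$, and they span $e_{x_0}\Phi(X)$ by Proposition \ref{prop:group}(c). By Proposition \ref{prop:group}(b),
\[\dim X=\dim e_{x_0}\Phi(X)\leq[L:N_0]\leq J(c).\qedhere\]
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:prim}]
By Lemma \ref{lem:red}, we may assume that $A$ is PI, that the action is strongly primitive, and that \eqref{E1.1.1} holds.

Each element of $\wh N_0$ has a power in $T$ whose exponent is nonzero in $k$. So the commuting operators by which $\wh N_0$ acts on $\Phi(V)$ are diagonalizable. Each weight space in $e_x\Phi(V)$ lies in a single $V(x,y)$, because $T\subset\wh N_0$.

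Since $\Phi$ is monoidal, the algebra $\Phi(\End_k(V))=\Phi(V\otimes V^*)$ has $(x,x)$-component $\bigoplus_y\End_k(V(x,y))$. As $N_0$ is normal in $G$, the projections onto the weight spaces span a $\wh G$-stable unital subalgebra. By Proposition \ref{prop:group}(b,c), it comes from an $H$-stable subalgebra of $\End_k(V)$ whose dimension is the number of weights in $e_x\Phi(V)$. This number is at most $\dim V$. By strong primitivity, it equals $1$.

Thus, for each $x$, only one $V(x,y)$ is nonzero, and $\wh N_0$ acts on it by a character. It follows that $\wh N_0$ acts on every $e_x\Phi(V^{\otimes m})$ by a character; write $\chi_m$ for this character when $x=x_0$. By \eqref{E1.1.1}, $\wh N_0$ acts trivially on $\Phi(V^{\otimes l})$. So $\chi_{m+l}=\chi_m$.

By Proposition \ref{prop:group}(c), the simple $H$-modules give distinct irreducible representations of $\wh L$, and $\wh N_0$ acts on each by one of $\chi_0,\dots,\chi_{l-1}$. By Frobenius reciprocity, the squares of the dimensions of those with a given character sum to at most $[L:N_0]$. Therefore
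$$\dim H=\sum_X(\dim X)^2\leq l\,[L:N_0]\leq l\,J(c).$$
The Hilbert series determines $l$ and a value of $c$. There are only finitely many semisimple and cosemisimple Hopf algebras over $k$ of each dimension \cite{St}, so the last assertion follows.
\end{proof}

\begin{remark}\label{rem:G}
The proof of Theorem \ref{thm:core} also restricts the whole group $G$. The subgroup $N_0$ is abelian, since $G$ acts faithfully on $Z(B)$. The group $K/N_0$ has bounded order, and $G/K$ is a quotient of $\mc G/N$. Passing to the centralizer of $K/N_0$, we see that $G/N_0$ has a nilpotent subgroup of bounded index and class.
\end{remark}

\section{Examples}\label{sec5}

Here $\ch k=0$. The first example shows what the construction gives in the classical case.

\begin{example}
Let $H=k\Gamma$ for a finite group $\Gamma\subset GL(V)$, and let $A$ be the symmetric algebra of $V$. Then $P$ is the algebra of functions on a free orbit, and $\mc M$ has one simple object. We have $B=A$ and $G=L\cong\Gamma$. The subgroup $N_0$ is an abelian normal subgroup of bounded index, as in Jordan's theorem.
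\end{example}

The next two examples take place on quantum planes, where $c=1$.

\begin{example}
Semisimplicity cannot be dropped from Theorem \ref{thm:main}. Let $q$ be a root of unity of odd order $\ell\geq3$. The small quantum group $u_q(\mathfrak{sl}_2)$ acts inner-faithfully on a quantum plane; see \cite{CKWZ}. It has a simple module of dimension $\ell$.
\end{example}

\begin{example}
Simple modules cannot be replaced by simple comodules. Let $\ell\geq3$ be odd, and let $\Gamma=(\Z/\ell)^2\rtimes\Z/2$ act on $k[x_1,x_2]$ by monomial matrices. Let $H$ be the Drinfeld twist of $k\Gamma$ by a nondegenerate $2$-cocycle on the character group of $(\Z/\ell)^2$. Then $H$ acts inner-faithfully on the twisted algebra, which is a quantum plane at a root of unity of order $\ell$.

The simple $H$-modules are those of $\Gamma$, and have dimension at most $2$. The transposition inverts the class of the cocycle, and the square of this class is again nondegenerate. By the description of $H^*$ in \cite{EG2}, $H$ therefore has a simple comodule of dimension $\ell$.
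\end{example}

Theorem \ref{thm:main} says nothing when $H$ is commutative, whereas Remark \ref{rem:G} still has content. We end by asking whether that remark can be sharpened.

\begin{question}
Does the group $G$ of Section \ref{sec2} always have an abelian subgroup of bounded index?
\end{question}

\end{document}
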